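\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Entropy of quantum limits and random translations]{Entropy of quantum limits on the multidimensional torus: a short proof by random translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rivi\`ere proved that every semiclassical measure $\mu$ of a quantizable matrix $A\in Sp(2d,\Z)$ satisfies
$$h_{KS}(\mu,A)\geq\sum_{\beta\in\mathrm{sp}(A)}\max\left(\log|\beta|-\frac{\lambda_{\max}}{2},0\right),$$
where $e^{\lambda_{\max}}$ is the spectral radius of $A$. We give a short proof which needs no pseudodifferential calculus. It rests on the fact that the von Neumann entropy of a randomly translated eigenvector is exactly subadditive in time. As this remains true after the Ehrenfest time, the same argument gives the conjectured bound, half of the maximal entropy, when the characteristic polynomial of $A$ is irreducible over $\mathbb{Q}$.
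\end{abstract}

\maketitle

\section{Introduction}

A central question of quantum chaos is how strongly the stationary states of a quantum system can concentrate when its classical dynamics is unstable. The automorphisms of $\T^{2d}=\R^{2d}/\Z^{2d}$ given by matrices $A\in Sp(2d,\Z)$ are a standard model for this question. Following~\cite{Ri}, we call $A$ \emph{quantizable} if $1$ is not one of its eigenvalues. Such a matrix has, for each $N\geq1$, a unitary propagator acting on a space of dimension $N^d$. The limits as $N\to\infty$ of the phase space distributions of its eigenvectors are $A$-invariant probability measures, called \emph{semiclassical measures}.

For ergodic $A$, most eigenvectors equidistribute~\cite{BDB}, but there can be exceptions. Faure, Nonnenmacher and De Bi\`evre obtained the limit $\frac12(\delta_0+\mathrm{Leb})$ for $d=1$~\cite{FNDB}, and Kelmer obtained limits carried by proper subtori in higher dimension~\cite{Ke}. Lower bounds on the Kolmogorov--Sinai entropy $h_{KS}$ limit this kind of concentration.

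\subsection{Statement of the main theorem}

Let $\beta_1,\dots,\beta_{2d}$ be the eigenvalues of $A$, repeated according to multiplicity, and set
$$\lambda_{\max}:=\max_i\log|\beta_i|,\qquad\Lambda_+:=\sum_{i=1}^{2d}\max(\log|\beta_i|,0).$$
The first entropy bounds concern Anosov geodesic flows and are due to Anantharaman, Koch and Nonnenmacher~\cite{An,AN,AKN}. For a hyperbolic matrix, the bound of~\cite{AKN} reads $h_{KS}\geq\Lambda_+-d\lambda_{\max}/2$, and these authors conjectured that $h_{KS}\geq\Lambda_+/2$. Our purpose is to give a simple proof of the following improvement of their bound.

\begin{theo}[Rivi\`ere~\cite{Ri}]\label{t:main}
If $A\in Sp(2d,\Z)$ is quantizable and $\mu$ is a semiclassical measure of $A$, then
$$h_{KS}(\mu,A)\geq\sum_{i=1}^{2d}\max\left(\log|\beta_i|-\frac{\lambda_{\max}}{2},0\right).$$
\end{theo}

Jordan blocks and eigenvalues of modulus one are allowed. Other arguments are available for $d=1$~\cite{Br,Ri1}. In general, the only earlier proof that we know is the original one, on which the recent work~\cite{RW} also relies.

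A different choice of time in the last step of our proof gives a second bound, which we have not found in the literature. For an irreducible factor $P\in\mathbb{Q}[X]$ of the characteristic polynomial of $A$, let $\theta(P)$ be the average of $\max(\log|\beta|,0)$ over the roots $\beta$ of $P$. Let $\theta$ be the largest of these averages.

\begin{theo}\label{t:half}
Under the same assumptions, $h_{KS}(\mu,A)\geq\Lambda_+-d\theta$. In particular, $h_{KS}(\mu,A)\geq\Lambda_+/2$ if all the $\theta(P)$ are equal, for instance if the characteristic polynomial is irreducible.
\end{theo}

We do not prove the conjecture for general $A$.

\subsection{Strategy of the proof}

As in~\cite{AN,AKN,Ri}, we bound a quantum entropy from below at a time of order $\log N$, and come back to bounded times by subadditivity. In~\cite{Ri}, this entropy is the Shannon entropy of a refined partition. One then needs a positive quantization built on a symplectic normal form of $A$, a long time Egorov theorem, the Maassen--Uffink inequality, and a norm estimate which uses kernel bounds, nonstationary phase and the Cotlar--Stein lemma.

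We avoid all of these by changing the entropy. We translate the eigenvector in phase space by
$$N^{-1}(k_0+Ak_1+\dots+A^{n-1}k_{n-1}),$$
where the $k_t$ are independent and uniform in a fixed cube of $\Z^{2d}$, and we take the von Neumann entropy of the resulting mixed state. Translations commute up to phases, so their actions on states commute exactly. This makes the entropy subadditive in $n$ with no remainder, and the semiclassical limit is only needed for finitely many Fourier coefficients at a time. For the lower bound, we compare the Gram matrix of the translates with a block of the discrete Fourier transform, whose norm is estimated by one Poisson summation.

The ingredients have the following origins. Our entropy is the quantity underlying the dynamical entropy of Alicki and Fannes~\cite{AF}, for a partition of unity made of translation operators. That dynamical entropy was studied for cat maps in the tracial state in~\cite{AFTA,BCDFV}, and its relation with $h_{KS}$ for classical systems, of which we reprove the half that we need, is in~\cite{AAFT}. Lemma~\ref{l:subadd} is an instance of the data processing inequality. It is a quantum form of an inequality of Kaimanovich and Vershik~\cite{KV}, and data processing has been applied to random phase space translations before, for example in~\cite{HKV}. Lemma~\ref{l:spread} is related to Peters' computation of entropy on the dual group~\cite{Pe}. Lemma~\ref{l:uncertainty} uses Schur's argument for entrywise products of matrices, and proposition~\ref{p:sieve} is a double large sieve inequality in the sense of~\cite{BI}. The averages $\theta(P)$ appear, for the same arithmetic reason as here, in the study of noisy toral maps~\cite{FW,FNW}. Our contribution is to evaluate this entropy on eigenvectors and to deduce bounds on semiclassical measures.

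\subsection{Organization of the article}

Section~\ref{s:QM} fixes the setting and section~\ref{s:lin} describes the random translations. Section~\ref{s:entropy} defines the entropy and compares it with $h_{KS}$. Theorem~\ref{t:main} is proved in section~\ref{s:proof}, using a matrix estimate established in section~\ref{s:sieve}. Section~\ref{s:half} contains the proof of theorem~\ref{t:half}. For completeness, the appendix proves the two textbook entropy inequalities that we use.

\section{Quantum mechanics on the torus}\label{s:QM}

Let $\sigma((x,\xi),(x',\xi')):=\xi\cdot x'-x\cdot\xi'$ be the symplectic form on $\R^{2d}$. We write the characters of $\T^{2d}$ as $e_k:=e^{2i\pi\sigma(k,\cdot)}$ with $k\in\Z^{2d}$, so that $e_{Ak}=e_k\circ A^{-1}$. Scalar products are linear in the second variable.

The standard quantization~\cite{BDB,BoDB} provides a Hilbert space $\mathcal{H}_N$ of dimension $N^d$, unitary operators $W_N(k)$ of translation by $k/N$, and a unitary propagator $M_N$. They satisfy, for $k,l\in\Z^{2d}$,
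\begin{equation}\label{e:weyl}
W_N(k)W_N(l)=e^{i\pi\sigma(k,l)/N}W_N(k+l),\qquad M_NW_N(k)M_N^{-1}=W_N(Ak).
\end{equation}
In particular $W_N(k)^*=W_N(-k)$. In~\cite{Ri} these objects are written $\mathcal{H}_N(\kappa)$, $U_\kappa(k/N)$ and $M_\kappa(A)$. Quantizability only serves to find a suitable Floquet parameter $\kappa$, which plays no role below.

The Weyl quantization of $e_k$ is $W_N(k)$, and its anti-Wick quantization is $\Op_N^{AW}(e_k)=e^{-\pi\|k\|^2/(2N)}W_N(k)$. A probability measure $\mu$ is a semiclassical measure if, along some sequence $N\to\infty$, there are unit eigenvectors $\psi_N$ of $M_N$ such that $\langle\psi_N,\Op_N^{AW}(a)\psi_N\rangle\to\int a\,d\mu$ for all smooth $a$. We fix such a measure and such a sequence, along which all limits in $N$ are taken. Thus
\begin{equation}\label{e:limit}
\forall k\in\Z^{2d},\qquad\langle\psi_N,W_N(k)\psi_N\rangle\longrightarrow\int_{\T^{2d}}e_k\,d\mu.
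\end{equation}
Relations~\eqref{e:weyl} and~\eqref{e:limit} imply that $\mu$ is $A$-invariant. They are all that we use about the quantization.

\section{Lyapunov exponents and random lattice points}\label{s:lin}

Set $\lambda_i:=\big|\log|\beta_i|\big|$. The spectrum of $A$ is invariant under $\beta\mapsto\beta^{-1}$, so $\sum_{i=1}^{2d}\lambda_i=2\Lambda_+$. Let $E_\lambda\subset\R^{2d}$ be the spectral subspace of $A$ for the eigenvalues of modulus $e^{\pm\lambda}$, and fix a basis $(v_i)$ of $\R^{2d}$ with $v_i\in E_{\lambda_i}$. Then
\begin{equation}\label{e:orth}
\lambda_i\neq\lambda_j\ \Longrightarrow\ \sigma(v_i,v_j)=0.
\end{equation}
Indeed, if $u,u'$ are generalized eigenvectors for $\beta,\beta'$ and $|\beta\beta'|\neq1$, then $\sigma(u,u')=\sigma(A^tu,A^tu')$ tends to $0$ in one of the two time directions.

Given a cube $Q=\{-L,\dots,L\}^{2d}$, let $p_n$ be the image of the uniform probability on $Q^n$ under the homomorphism
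$$s_n:(\Z^{2d})^n\to\Z^{2d},\qquad s_n(k_0,\dots,k_{n-1}):=\sum_{t=0}^{n-1}A^tk_t.$$
Writing $A_*$ for the image of a measure under $A$, we have
\begin{equation}\label{e:conv}
p_{n+m}=p_n*A^n_*p_m.
\end{equation}

\begin{lemm}\label{l:spread}
For every $\epsilon>0$, there are a cube $Q$ and a constant $C$ such that $\max p_n\leq Ce^{-n(\Lambda_+-\epsilon)}$ for all $n\geq1$.
\end{lemm}

\begin{proof}
We may assume $\Lambda_+>0$. For $x\in\R^{2d}$, define $[x]\in\Z^{2d}$ by $x-[x]\in[-\frac12,\frac12)^{2d}$. The set $K:=\{[Ax]-A[x]:x\in\R^{2d}\}\subset\Z^{2d}$ is bounded, hence finite. If $[x]=0$, a telescoping sum gives
$$[A^nx]=\sum_{t=0}^{n-1}A^t\big([A^{n-t}x]-A[A^{n-t-1}x]\big)\in s_n(K^n).$$
Let $E^+$ be the spectral subspace for the eigenvalues of modulus $>1$, and $U:=\{x\in E^+:[x]=0\}$. In $E^+$, the set $A^nU$ has volume $e^{n\Lambda_+}\mathrm{vol}(U)$, and each unit cube of $\R^{2d}$ contains a bounded amount of this volume. Hence $|s_n(K^n)|\geq ce^{n\Lambda_+}$ for some $c>0$.

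Now fix $l\in\Z^{2d}$. The set $Y:=Q^n\cap s_n^{-1}(l)$ has $|Q|^np_n(l)$ elements. Its translates by elements of $K^n$ with different images under $s_n$ are disjoint subsets of $(Q+K)^n$. Therefore
$$ce^{n\Lambda_+}|Q|^np_n(l)\leq|Q+K|^n,$$
and it suffices to take $L$ so large that $|Q+K|\leq e^\epsilon|Q|$.
\end{proof}

\section{A quantum entropy adapted to the dynamics}\label{s:entropy}

\subsection{Definition}

A \emph{state} is a nonnegative operator $\rho$ of finite rank and trace $1$. Its entropy $S(\rho):=-\Tr\rho\log\rho$ satisfies $0\leq-\log\|\rho\|\leq S(\rho)\leq\log\operatorname{rank}\rho$. When the range of $\rho$ is contained in that of $\rho'$, the relative entropy is $D(\rho\|\rho'):=\Tr\rho(\log\rho-\log\rho')$. For finite convex combinations with weights $t_j>0$, one has
\begin{align}
S\Big(\sum_jt_j\rho_j\Big)&\leq\sum_jt_jS(\rho_j)-\sum_jt_j\log t_j,\label{e:mix}\\
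D\Big(\sum_jt_j\rho_j\,\Big\|\sum_jt_j\rho'_j\Big)&\leq\sum_jt_jD(\rho_j\|\rho_j').\label{e:convex}
\end{align}
See~\cite[Chapter 11]{NC} or appendix~\ref{a:ineq}.

Consider a Hilbert space, a unit vector $\psi$, and unitary operators $(W(k))_{k\in\Z^{2d}}$ such that $W(k)W(l)$ is always a scalar multiple of $W(k+l)$. Let $\Pi$ be the orthogonal projection onto $\mathbb{C}\psi$. For a finitely supported probability $p$ on $\Z^{2d}$, define
$$T_k\rho:=W(k)\rho W(k)^*,\qquad T_p:=\sum_kp(k)T_k,\qquad F(p):=S(T_p\Pi).$$
If $V$ is the operator with columns $\sqrt{p(k)}\,W(k)\psi$, then $T_p\Pi=VV^*$ has the same nonzero eigenvalues as $V^*V$. Thus
\begin{equation}\label{e:gram}
F(p)=S(G(p)),\qquad G(p):=\Big(\sqrt{p(k)p(l)}\,\langle W(k)\psi,W(l)\psi\rangle\Big)_{k,l\in\operatorname{supp}p}.
\end{equation}
We use this construction in two cases.
\begin{itemize}
\item We write $F_N$ and $G_N$ for the operators $W_N(k)$ and the vector $\psi_N$.
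\item For a probability measure $\nu$ on $\T^{2d}$, we write $F_\nu$ and $G_\nu$ for the multiplications by $e_k$ on $L^2(\nu)$ and the vector $1$. The entries of $G_\nu(p)$ are $\sqrt{p(k)p(l)}\int e_{l-k}\,d\nu$.
\end{itemize}
For every $t\in\Z$, comparing Gram matrices gives
\begin{equation}\label{e:inv}
F_N(A_*^tp)=F_N(p),\qquad F_\nu(A_*^tp)=F_{A_*^{-t}\nu}(p).
\end{equation}
The first identity uses~\eqref{e:weyl} and the fact that $\psi_N$ is an eigenvector, and the second uses $e_{Ak}=e_k\circ A^{-1}$.

\subsection{Exact subadditivity}

\begin{lemm}\label{l:subadd}
For all finitely supported probabilities $p$ and $q$, one has $F(p*q)\leq F(p)+F(q)$.
\end{lemm}

\begin{proof}
Scalar factors cancel under conjugation, so $T_kT_l=T_{k+l}$. Hence $T_q$ commutes with every $T_k$, and $T_{p*q}=T_pT_q$. For any state $\rho$, the definition of $D$ gives
$$S(T_p\rho)-S(\rho)=\sum_{k\in\operatorname{supp}p}p(k)D(T_k\rho\|T_p\rho).$$
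Since $D$ is invariant under unitary conjugation, \eqref{e:convex} gives $D(T_q\rho\|T_q\rho')\leq D(\rho\|\rho')$. Applying the identity above to $T_q\Pi$ and then to $\Pi$, we obtain
\[F(p*q)-F(q)=\sum_kp(k)D(T_qT_k\Pi\|T_qT_p\Pi)\leq\sum_kp(k)D(T_k\Pi\|T_p\Pi)=F(p).\qedhere\]
\end{proof}

\subsection{Comparison with the Kolmogorov--Sinai entropy}

For a finite Borel partition $\mathcal{P}$ of $\T^{2d}$, set $H_\mu(\mathcal{P}):=-\sum_{B\in\mathcal{P}}\mu(B)\log\mu(B)$ and $\mathcal{P}_m:=\bigvee_{t=0}^{m-1}A^t\mathcal{P}$. Recall that $h_{KS}(\mu,A)$ is the supremum over $\mathcal{P}$ of $\lim_mH_\mu(\mathcal{P}_m)/m$.

\begin{prop}\label{p:KS}
For every cube $Q$ and every sequence of integers $n_N\to\infty$,
$$h_{KS}(\mu,A)\geq\limsup_{N\to\infty}\frac{F_N(p_{n_N})}{n_N}.$$
\end{prop}

\begin{proof}
By~\eqref{e:conv}, \eqref{e:inv} and lemma~\ref{l:subadd}, the sequence $n\mapsto F_N(p_n)$ is subadditive. As $F_N(p_1)\leq\log|Q|$, Euclidean division gives $F_N(p_n)\leq\frac nmF_N(p_m)+m\log|Q|$ for all $n,m\geq1$. Moreover, for fixed $k$ and $l$,
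$$\langle W_N(k)\psi_N,W_N(l)\psi_N\rangle=e^{-i\pi\sigma(k,l)/N}\langle\psi_N,W_N(l-k)\psi_N\rangle\longrightarrow\int e_{l-k}\,d\mu.$$
For fixed $m$, the matrices $G_N(p_m)$, whose size is fixed, thus converge to $G_\mu(p_m)$. By continuity of $S$,
\begin{equation}\label{e:fixed}
\forall m\geq1,\qquad\limsup_{N\to\infty}\frac{F_N(p_{n_N})}{n_N}\leq\frac{F_\mu(p_m)}{m}.
\end{equation}

Let $\eta>0$. If $\nu$ is carried by a set of diameter $r$ containing a point $x$, then $G_\nu(p_1)$ is within $O_Q(r)$ of $G_{\delta_x}(p_1)$, which has rank one and entropy zero. Now $S$ is uniformly continuous on the states of $\mathbb{C}^Q$. We can therefore fix a finite partition $\mathcal{P}$ so fine that $F_\nu(p_1)\leq\eta$ whenever $\nu$ is carried by one of its atoms.

For $B\in\mathcal{P}_m$ with $\mu(B)>0$, let $\mu_B$ be the normalized restriction of $\mu$ to $B$. For $0\leq t<m$, the measure $A_*^{-t}\mu_B$ is carried by an atom of $\mathcal{P}$. Hence lemma~\ref{l:subadd} and~\eqref{e:inv} give
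$$F_{\mu_B}(p_m)\leq\sum_{t=0}^{m-1}F_{\mu_B}(A^t_*p_1)=\sum_{t=0}^{m-1}F_{A_*^{-t}\mu_B}(p_1)\leq m\eta.$$
Since $G_\mu(p_m)=\sum_B\mu(B)G_{\mu_B}(p_m)$, inequality~\eqref{e:mix} yields $F_\mu(p_m)\leq m\eta+H_\mu(\mathcal{P}_m)$. We insert this in~\eqref{e:fixed}, and let $m\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Proof of theorem~\ref{t:main}}\label{s:proof}

\subsection{An uncertainty principle}

For a finite set $X\subset\Z^{2d}$, consider the matrix
$$\Omega_X:=(\omega_{kl})_{k,l\in X},\qquad\omega_{kl}:=e^{-2i\pi\sigma(k,l)/N},$$
and denote by $\|\Omega_X\|$ its operator norm on $\ell^2(X)$.

\begin{lemm}\label{l:uncertainty}
If the probability $p$ is supported in $X$, then $F_N(p)\geq-\log\max p-\log\|\Omega_X\|$.
\end{lemm}

\begin{proof}
By~\eqref{e:weyl}, $W_N(k)^*W_N(l)=\omega_{kl}W_N(l)W_N(k)^*$. Let $(f_j)$ be an orthonormal basis of $\mathcal{H}_N$ and $a_{kj}:=\langle W_N(k)^*\psi_N,f_j\rangle$. Then $\sum_j|a_{kj}|^2=1$ and
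$$\langle W_N(k)\psi_N,W_N(l)\psi_N\rangle=\omega_{kl}\langle W_N(l)^*\psi_N,W_N(k)^*\psi_N\rangle=\omega_{kl}\sum_j\overline{a_{kj}}\,a_{lj}.$$
Given a vector $c$ indexed by $\operatorname{supp}p$, set $c^{(j)}_k:=\sqrt{p(k)}\,a_{kj}c_k$, extended by zero to $X$. We get
$$\langle c,G_N(p)c\rangle=\sum_j\langle c^{(j)},\Omega_Xc^{(j)}\rangle\leq\|\Omega_X\|\sum_kp(k)|c_k|^2.$$
So $\|G_N(p)\|\leq\|\Omega_X\|\max p$, and we conclude with $S(\rho)\geq-\log\|\rho\|$.
\end{proof}

\subsection{Estimate of $\|\Omega_X\|$}

The following bound is proved in section~\ref{s:sieve}.

\begin{prop}\label{p:sieve}
Let $R_1,\dots,R_{2d}\in[1,N]$ satisfy $R_i=R_j$ whenever $\lambda_i=\lambda_j$, and let
$$X:=\Z^{2d}\cap\Big\{\sum_ix_iv_i:\ |x_i|\leq R_i\text{ for all }i\Big\}.$$
Then $\|\Omega_X\|\leq C\prod_{i=1}^{2d}\min(R_i,\sqrt N)$, where $C$ depends only on the basis $(v_i)$.
\end{prop}

\subsection{The conclusion}

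Fix $\epsilon>0$ and a cube $Q$ given by lemma~\ref{l:spread}. Set
$$n:=\left\lfloor\frac{\log N}{\lambda_{\max}+\epsilon}\right\rfloor,\qquad R_i:=e^{n(\lambda_i+\epsilon)}\in[1,N].$$
The probability $A_*^{-n}p_{2n}$ is carried by the points $\sum_{t=-n}^{n-1}A^tk_t$ with $k_t\in Q$. By the Jordan decomposition, the $v_i$-coordinate of such a point is $O_{A,Q}(n^{2d}e^{n\lambda_i})$. For large $N$, these points thus belong to the set $X$ of proposition~\ref{p:sieve}. That proposition, together with~\eqref{e:inv} and lemmas~\ref{l:spread} and~\ref{l:uncertainty}, gives
$$F_N(p_{2n})=F_N(A_*^{-n}p_{2n})\geq2n(\Lambda_+-\epsilon)-\sum_{i=1}^{2d}\min\left(n(\lambda_i+\epsilon),\frac{\log N}{2}\right)-O(1).$$
We divide by $2n$ and apply proposition~\ref{p:KS}:
$$h_{KS}(\mu,A)\geq\Lambda_+-\epsilon-\frac12\sum_{i=1}^{2d}\min\left(\lambda_i+\epsilon,\frac{\lambda_{\max}+\epsilon}{2}\right).$$
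Let $\epsilon\to0$. Since $\Lambda_+=\frac12\sum_i\lambda_i$ and the spectrum is invariant under inversion, we find
$$h_{KS}(\mu,A)\geq\frac12\sum_{i=1}^{2d}\max\left(\lambda_i-\frac{\lambda_{\max}}2,0\right)=\sum_{i=1}^{2d}\max\left(\log|\beta_i|-\frac{\lambda_{\max}}2,0\right).\qquad\square$$

\section{The matrix estimate: proof of proposition~\ref{p:sieve}}\label{s:sieve}

Let $|\cdot|$ be the supremum norm in the basis $(v_i)$, and define $R$ by $Rv_i=R_iv_i$. Then $X=\{k\in\Z^{2d}:|R^{-1}k|\leq1\}$, and~\eqref{e:orth} gives $\sigma(Ru,w)=\sigma(u,Rw)$. Fix a Schwartz function $g\geq0$, with $g\geq1$ on $\{|u|\leq1\}$, such that
$$\hat g(w):=\int_{\R^{2d}}g(u)e^{-2i\pi\sigma(u,w)}du$$
is supported in $\{|w|\leq1\}$. A multiple of $|\hat\chi|^2$ will do, where $\chi\geq0$ is a smooth bump supported close enough to $0$. For $c\in\ell^2(X)$, the Poisson formula gives
\begin{align*}
\|\Omega_Xc\|^2&\leq\sum_{k\in\Z^{2d}}g(R^{-1}k)\Big|\sum_{l\in X}c_le^{-2i\pi\sigma(k,l)/N}\Big|^2\\
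&=\det R\sum_{l,l'\in X}\ \sum_{m\in\Z^{2d}}c_l\overline{c_{l'}}\ \hat g\left(\frac{R(l-l'-Nm)}{N}\right).
\end{align*}
In a nonzero term, $|R(l-l'-Nm)|\leq N$. As $1\leq R_i\leq N$, we have $|l-l'-Nm|\leq N$ and $|l-l'|\leq2N$. So $|m|\leq3$, which leaves a bounded number of values of $m$.

For fixed $l$ and $m$, the $v_i$-coordinate of $l'$ is confined to an interval of length $2\min(R_i,N/R_i)\geq2$. A box whose sides are all at least $1$ contains at most a constant times its volume in lattice points. Hence each $l$ occurs in at most $C\prod_i\min(R_i,N/R_i)$ nonzero terms, and by symmetry so does each $l'$. Using $2|c_lc_{l'}|\leq|c_l|^2+|c_{l'}|^2$, we obtain
$$\|\Omega_X\|^2\leq C\|\hat g\|_\infty\prod_{i=1}^{2d}R_i\min(R_i,N/R_i)=C\|\hat g\|_\infty\prod_{i=1}^{2d}\min(R_i^2,N).\qquad\square$$

\section{Longer times: proof of theorem~\ref{t:half}}\label{s:half}

Fix $\epsilon>0$ and a cube $Q$ given by lemma~\ref{l:spread}. This time, take $n:=\lfloor\log N/(\theta+\epsilon)\rfloor$ and $X:=\operatorname{supp}p_n$. We claim that, for large $N$, the points of $X$ are distinct modulo $N$.

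For an eigenvalue $\beta$, let $Z_\beta$ be the projection onto the kernel of $(A-\beta)^{2d}$ along its range. Its entries lie in $\mathbb{Q}(\beta)$, and the embedding which sends $\beta$ to a conjugate $\beta'$ sends $Z_\beta$ to $Z_{\beta'}$. Choose an integer $b\geq1$ such that the entries of all the $bZ_\beta$ are algebraic integers.

Suppose that $l\in X-X$ is a nonzero element of $N\Z^{2d}$. As the $Z_\beta$ add up to the identity, some $bZ_\beta l/N$ has a nonzero coordinate $z$. This is an algebraic integer of $\mathbb{Q}(\beta)$, so its norm has modulus at least $1$. On the other hand, $\|Z_{\beta'}l\|=O(n^{2d}\max(1,|\beta'|)^n)$ for every eigenvalue $\beta'$. If $P$ is the minimal polynomial of $\beta$, the norm of $z$ therefore has modulus at most
$$\prod_{P(\beta')=0}\frac{Cn^{2d}\max(1,|\beta'|)^n}{N}=\left(\frac{Cn^{2d}e^{n\theta(P)}}{N}\right)^{\deg P}\leq\left(Cn^{2d}e^{-n\epsilon}\right)^{\deg P}.$$
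This is less than $1$ for large $N$, which proves the claim.

It follows that $\Omega_X$ is a submatrix of $(\omega_{kl})_{k,l\in(\Z/N\Z)^{2d}}$, which is $N^d$ times a unitary matrix. Lemmas~\ref{l:spread} and~\ref{l:uncertainty} give
$$F_N(p_n)\geq n(\Lambda_+-\epsilon)-d\log N-O(1).$$
By proposition~\ref{p:KS}, $h_{KS}(\mu,A)\geq\Lambda_+-\epsilon-d(\theta+\epsilon)$, and we let $\epsilon\to0$. Finally, if all the $\theta(P)$ are equal, then $\Lambda_+=2d\theta$.\qed

\appendix

\section{Proof of inequalities~\eqref{e:mix} and~\eqref{e:convex}}\label{a:ineq}

Both arguments are classical. The states involved have finite rank, so we may work in finite dimension.

For~\eqref{e:mix}, let $\rho=\sum_jt_j\rho_j$ and $\delta>0$. Since $\rho\geq t_j\rho_j$ and the logarithm is operator monotone,
$$-\Tr t_j\rho_j\log(\rho+\delta)\leq-\Tr t_j\rho_j\log(t_j\rho_j+\delta).$$
It remains to sum over $j$ and to let $\delta\to0$.

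Inequality~\eqref{e:convex} is due to Lindblad~\cite{Li}, and we follow the method of Lesniewski and Ruskai~\cite{LR}. It suffices to check that
\begin{equation}\label{e:var}
D(\rho\|\rho')=\int_0^\infty\sup_Y\Big(2\operatorname{Re}\Tr Y^*(\rho-\rho')-\Tr Y^*\rho'Y-t\Tr Y\rho Y^*\Big)\frac{dt}{(1+t)^2},
\end{equation}
where $Y$ runs over all matrices, because a supremum of linear functions of $(\rho,\rho')$ is convex. Take orthonormal eigenbases, $\rho u_i=r_iu_i$ and $\rho'w_j=s_jw_j$, and put $y_{ji}:=\langle w_j,Yu_i\rangle$. The expression to be maximized is
$$\sum_{i,j}\Big(2\operatorname{Re}\big(\overline{y_{ji}}(r_i-s_j)\langle w_j,u_i\rangle\big)-(s_j+tr_i)|y_{ji}|^2\Big).$$
If $s_j=0$, the condition on the ranges gives $r_i\langle w_j,u_i\rangle=0$, and the corresponding term has maximum $0$. The other terms have maximum $|\langle w_j,u_i\rangle|^2(r_i-s_j)^2/(s_j+tr_i)$. For $r\geq0$ and $s>0$, partial fractions give
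$$\int_0^\infty\frac{(r-s)^2}{(s+tr)(1+t)^2}\,dt=r\log\frac rs-r+s.$$
After summation, the right side of~\eqref{e:var} equals $D(\rho\|\rho')-\Tr\rho+\Tr\rho'=D(\rho\|\rho')$.\qed

\end{document}
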